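\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\tmf}{\mathit{tmf}}
\newcommand{\Sq}{\mathrm{Sq}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\bT}{\overline{T}}
\newcommand{\bQ}{\overline{Q}}
\newcommand{\kb}{\bar{\kappa}}
\DeclareMathOperator*{\colim}{colim}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
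\newtheorem*{conventions}{Conventions}

\begin{document}

\title[An exotic sphere with almost no symmetry]
{An exotic sphere which bounds a spin manifold and has degree of symmetry at most one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a compact Lie group acting smoothly and effectively on a homotopy
$20$-sphere of order divisible by $8$ has dimension at most one. Such a sphere bounds a
spin manifold and carries a metric of positive scalar curvature, so the converse of the
Lawson--Yau theorem fails for homotopy spheres. The sphere of order $8$ represents the
$v_2$-periodic element $\kb$, so we also obtain a negative answer to a question of
Botvinnik and Quigley on symmetry and chromatic height. Our methods involve a class in the
stable cohomotopy of the Borel construction, its passage to the fixed set of an involution,
and detection by topological modular forms.
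\end{abstract}

\maketitle

The \emph{degree of symmetry} of a closed manifold is the largest dimension of a compact Lie
group which acts on it smoothly and effectively. It has been known since the work of the
Hsiangs \cite{HH} that an exotic sphere is much less symmetric than the standard one, and
their estimates were later sharpened by Schultz and by Straume (see \cite{Sch85},
\cite{Straume}). These estimates exclude large groups. A result about small groups was
obtained in 1974 by Lawson and Yau \cite{LY}, who showed that a closed manifold with a
nontrivial action of $\SU(2)$ has a metric of positive scalar curvature. By a theorem of
Hitchin \cite{Hitchin}, it follows that an exotic sphere which does not bound a spin manifold
admits no effective action of a compact connected nonabelian group.

Every other homotopy sphere of dimension at least five has positive scalar curvature
\cite{GL}, and so this argument says nothing about it. One is led to ask whether the
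converse of the Lawson--Yau theorem holds: does every homotopy sphere which bounds a spin
manifold admit a nontrivial action of $\SU(2)$? This is the nonabelian companion of Schultz's
question \cite{Sch85} whether every exotic sphere admits a circle action. As far as we know,
no counterexample has been found, while many actions have been constructed; see for example
\cite{Bredon}, \cite{BQ} and \cite{BauerQ}. In the introduction to \cite{BQ}, Botvinnik and
Quigley ask a related question, which is suggested by the behaviour of Mahowald invariants.
If a homotopy sphere represents a $v_n$-periodic element of the stable stems, is its degree
of symmetry at least $n$?

In this article, we answer the Lawson--Yau converse and the question of Botvinnik and Quigley
in the negative. Let $\Sigma$ be a homotopy $20$-sphere whose order in
$\Theta_{20}\cong\Z/24$ is divisible by $8$. We prove that
\begin{center}
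\emph{every compact Lie group acting smoothly and effectively on $\Sigma$ has dimension at
most one.}
\end{center}
The sphere $\Sigma$ bounds a spin manifold, and its class in the $2$-primary $20$-stem is an
odd multiple of $\kb$, which is $v_2$-periodic \cite{BMQ}. We do not decide whether the
degree of symmetry is $0$ or $1$, so Schultz's question on circle actions is not settled here.

To see how the proof works, suppose that the circle $T$ acts effectively on $\Sigma$, and let
$V$ be the tangent representation at a fixed point. The class of $\Sigma$ extends from the
bottom cell of the Thom spectrum $BT^V$ to a map
\[
z(\Sigma):BT^V\longrightarrow \bS .
\]
This already forces the fixed set $F$ of the involution in $T$ to have dimension $4$ or $12$.
By Lin's theorem, $z(\Sigma)$ is determined by the analogous class $z(F)$, up to the image of
a twisted circle transfer. We show that $\kb$ is not in the image of the transfers which
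occur, so that $z(F)$ must be nonzero. If $F$ has dimension $12$, this says that a certain
bundle over $S^2$ with fiber $F$ represents $\kappa\in\pi_{14}$. The products $\eta\kappa$ and
$\nu\kappa$ then prevent the action from extending to a nonabelian group. For a torus of rank
two, they produce another circle for which $F$ has dimension $4$ and $z(F)=0$.

The idea of comparing an action with a linear one over the Borel construction, so as to obtain
obstructions in the stable stems, is due to Schultz \cite{Sch81,Sch85}. The relation between
Lin's theorem and fixed sets in exotic spheres was found by Stolz \cite{Stolz}, and was taken
up for the circle and $\SU(2)$ in \cite{BQ}. Bauer and Quigley \cite{BauerQ} used topological
modular forms to construct free actions. The groups in Section \ref{transfer} are twisted
versions of those calculated by Mosher \cite{Mosher} and Mukai \cite{Mukai}, although we do not
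use their calculations.

The paper is organised as follows. Section \ref{basic} lists the facts that we need about
$\bS$, $\tmf$ and the Steenrod algebra. In Section \ref{invariant}, we define the class $z(F)$
for a circle action on a mod $2$ homology sphere $F$, and in Section \ref{fixed} we show that
it is compatible with taking fixed points. Section \ref{transfer} is a calculation in the
homotopy of twisted projective spaces. These results are combined in Section \ref{circle} to
describe circle actions on $\Sigma$. In Section \ref{class}, we extend the leading term of
$z(F)$ to a characteristic class for arbitrary groups, and find a relation which it satisfies.
Finally, in Section \ref{larger}, we exclude $\SU(2)$, $\SO(3)$ and the torus of rank two. The
main result is Corollary \ref{main}.

\begin{conventions}
All actions on manifolds are smooth. Spectra, including the sphere spectrum $\bS$, are
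completed at $2$, and so are nonequivariant $K$-theory and $KO$-theory. We write $\pi_n$ for
$\pi_n\bS$. Cohomology has coefficients in $\F_2$ unless otherwise indicated. The cohomology
theories that we use take compact values on finite complexes, so no $\lim^1$ terms arise. A
\emph{homology sphere} is a closed smooth manifold with the mod $2$ homology of a sphere.

We write $T$ for the circle group, $C\subset T$ for the subgroup of order two, and
$\bT=T/C$. The standard representation of $T$ is $\lambda$, and $y$ generates $H^2(BT)$. A real
representation of $T$ of dimension $2d$ has $d$ \emph{weights}, which are integers defined up
to sign and which may be zero. The Borel construction of an $H$-space $X$ is $X_{hH}$, and
$X^\xi$ is the Thom spectrum of a virtual bundle $\xi$. A map $BH^W\to\bS$ is the same thing as
a map $S^W\to\bS$ of spectra with $H$-action. A Thom class in cohomology is always denoted by
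$U$.
\end{conventions}

\section{The $20$-stem and other basic facts}\label{basic}

In this section, we record the known calculations on which the paper depends. For Remarks
\ref{stems} and \ref{ext}, see the tables in Appendix A3 of \cite{Green}. For Remark
\ref{tmf}, see \cite{BR}.

\begin{remark}\label{stems}
We have $\pi_4=\pi_{12}=\pi_{13}=0$. The group $\pi_{14}\cong(\Z/2)^2$ is generated by
$\sigma^2$ and $\kappa$, and the kernel of the Kervaire invariant is $\{0,\kappa\}$ by
\cite{Browder}. Multiplication by $\eta$ is injective on $\pi_{16}$, and $8\pi_{18}=0$. The group
$\pi_{20}\cong\Z/8$ is generated by $\kb$. The product $\eta\kb$ is nonzero, and $\nu\kb$ has
order $8$. In $\pi_3\cong\Z/8$ we have $\eta^3=4\nu$.
\end{remark}

\begin{remark}\label{tmf}
The group $\pi_n\tmf$ vanishes for $n=5,7,11,13,19$, and $\pi_9\tmf=\eta\,\pi_8\tmf$. The
groups $\pi_{12}\tmf$ and $\pi_{16}\tmf$ are isomorphic to $\Z_2$. The groups $\pi_{14}\tmf$,
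$\pi_{15}\tmf$ and $\pi_{18}\tmf$ have order two, the first two being generated by $\kappa$ and
$\eta\kappa$. We have
\[
\pi_{17}\tmf=\eta\,\pi_{16}\tmf\oplus\langle\nu\kappa\rangle\cong(\Z/2)^2 .
\]
The unit map $\pi_{20}\to\pi_{20}\tmf$ is injective.
\end{remark}

\begin{remark}\label{ext}
Consider the $E_2$-term $\Ext^{s,t}(\F_2)$ of the Adams spectral sequence for $\bS$, in which
$s$ is the filtration and $t-s$ is the stem. In odd stems up to $19$, the nonzero classes of
filtration at most two are
\[
h_1,\ h_2,\ h_3,\ h_4,\qquad h_0h_2,\ h_0h_3,\ h_0h_4 .
\]
There is nothing in stem $4$, nothing of filtration at most three in stem $11$, and nothing of
filtration four in stem $16$. The only nonzero class of filtration four in stem $14$ is $d_0$.
The products $h_1h_3$, $h_1h_4$, $h_0h_3^2$, $h_1^3h_4$ and $h_1d_0$ are nonzero.
\end{remark}

\begin{remark}\label{borel}
By Smith theory, the fixed set of a finite $2$-group acting on a homology sphere $F$ is a
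homology sphere, where the empty set has dimension $-1$. If $E\cong(\Z/2)^2$ acts on $F$, then
Borel's formula \cite[Chapter XIII]{Borel} says that
\begin{equation}\label{borelformula}
\dim F-\dim F^E=\sum_{1\neq g\in E}\bigl(\dim F^g-\dim F^E\bigr).
\end{equation}
A torus acting on a homology sphere of even dimension has a fixed point, since the Euler
characteristic is $2$.
\end{remark}

\begin{notation}
A homotopy $20$-sphere has a unique stable framing compatible with its orientation, and this
identifies $\Theta_{20}$ with the integral $20$-stem $\Z/24$ \cite{KM}. Throughout the paper,
$\Sigma$ is a homotopy $20$-sphere of order divisible by $8$. Thus its framed bordism class
$[\Sigma]$ generates $\pi_{20}$.
\end{notation}

\section{An invariant of circle actions on homology spheres}\label{invariant}

In this section, $F$ is a homology sphere of dimension $f\in\{4,12,20\}$ with an action of
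$T$, which need not be effective. We choose a fixed point $p$ and write $W=T_pF$. The point $p$
gives a section $BT\subset F_{hT}$. We define a class $z(F)$ and establish one property of it in
each of the three dimensions.

\begin{lemma}\label{trivial}
We have $KO^{-1}(F_{hT},BT)=0$, and the class of $TF-W$ in $KO^0(F_{hT},BT)$ is zero.
\end{lemma}

\begin{proof}
The collapse map $F\to S^W$ is equivariant and is a mod $2$ homology equivalence. Hence
$F_{hT}/BT\simeq BT^W$ after completion. Let $n$ be the number of odd weights of $W$, so that
$\Sq^2(y^jU)=(j+n)y^{j+1}U$. Consider the skeleton $A=(\CP^N)^W$, where $N\equiv n \bmod 2$. Its
cells are even, and its $\Sq^2$-homology vanishes outside degree $f$. On the $E_3$-page of the
Atiyah--Hirzebruch spectral sequence, the terms contributing to $KO^{1}(A)$ and $KO^{-1}(A)$
are the $\Sq^2$-homology groups in degrees congruent to $2$ and $0$ modulo $8$, respectively.
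Since $f\equiv4\bmod 8$, both groups vanish. This proves the first claim. By the Bott sequence
$KO^1(A)\to KO^0(A)\to K^0(A)$, it also shows that $KO^0(A)$ is torsion free.

It remains to show that $TF$ and $W$ have the same rational Pontryagin classes on $F_{hT}$. The
difference $L(TF)-L(W)$ vanishes on the section, so it is equal to $aU$ for some
$a\in H^*(BT;\Q)$. Integration over the fiber shows that $\pm a$ is the integral of $L(TF)$. By
the $G$-signature theorem for the connected group $T$ \cite{ASinger}, this integral is the
signature of $F$, which is zero.
\end{proof}

\begin{definition}\label{zdef}
Let $B_\infty$ be the homotopy fiber of $BO\to BO^\wedge_2$. This space is mod $2$ acyclic, so
its Thom spectrum completes to $\bS$. By Lemma \ref{trivial}, the bundle $W-TF$ has a unique
lift $\theta_F$ to $B_\infty$ relative to the section. We call such a lift a \emph{$2$-adic
trivialisation}. It gives a map $u_F:F^{W-TF}\to\bS$ of spectra with $T$-action. Define $z(F)$ to
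be the composite
\[
S^W\longrightarrow F^{W-TF}\xrightarrow{\ u_F\ }\bS ,
\]
where the first map is the equivariant Pontryagin--Thom collapse. We regard $z(F)$ as a map
$BT^W\to\bS$.
\end{definition}

\begin{remark}\label{natural}
The restriction of $z(F)$ to the bottom cell is the framed bordism class of $F$ for a $2$-adic
framing. For $F=\Sigma$ it is $[\Sigma]$, because $\pi_{20}\SO=0$. If the action factors through
a quotient of $T$, then by the uniqueness of $\theta_F$ the class $z(F)$ is pulled back from
that quotient. In particular, for the trivial action it is pulled back from $\pi_f$.
\end{remark}

\begin{lemma}\label{four}
Suppose that $f=4$, and that the two weights of $W$ are both zero or have the same $2$-adic
valuation. Then $z(F)=0$.
\end{lemma}

\begin{proof}
If both weights are zero, then the action is trivial, and $\pi_4=0$. Otherwise, by Remark
\ref{natural}, we may divide by a subgroup which acts trivially and assume that both weights
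are odd. The zero section then induces an equivalence $\CP^\infty/\CP^1\simeq BT^W$. Consider
the exact sequence of reduced stable cohomotopy groups
\[
\pi^{-1}(\CP^\infty)\longrightarrow\pi^{-1}(\CP^1)\longrightarrow
\pi^0(\CP^\infty/\CP^1)\longrightarrow\pi^0(\CP^\infty).
\]
Ravenel \cite{Ravenel} showed that the completed dual of $\CP^\infty_+$ is
$\bS\vee\prod_{i\geq0}\Sigma\CP^\infty_+$, so the last group is zero. The cofiber sequence
$S^{-2}\to\CP^\infty_{-1}\to\CP^\infty_+\to S^{-1}$ gives a class in the first group. Its
restriction to $\CP^1$ generates $\pi^{-1}(\CP^1)=\pi_3$, because $\Sq^4y^{-1}=y$. Therefore
$\pi^0(\CP^\infty/\CP^1)=0$.
\end{proof}

\begin{definition}
Suppose that $f=12$. Since $\pi_{12}=\pi_{13}=0$, the map $z(F)$ lifts uniquely to the
connective cover $\tau_{\geq14}\bS$. It therefore has a \emph{leading term}
\[
z_1(F)\in H^{14}(BT^W;\pi_{14})\cong\pi_{14}.
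\]
\end{definition}

\begin{lemma}\label{kervaire}
If $f=12$, then $z_1(F)\in\{0,\kappa\}$.
\end{lemma}

\begin{proof}
The restriction of $z(F)$ to the two-cell complex $(\CP^1)^W$ is given by $z_1(F)$ on the top
cell. By Atiyah duality, we have $\pi^0((\CP^1)^W)\cong\pi_2((\CP^1)^{-W})$. This is the
completed bordism group of $14$-manifolds whose stable normal bundle lifts to
$B_\infty\times\CP^1\to BO$, where the map on the second factor classifies $-W$. By
construction, the restriction of $z(F)$ is the bordism class of $Z=F\times_TS^3$. Thus $[Z]$ is
the image of the framed bordism class $z_1(F)$.

The Wu class $v_8$ vanishes on $B_\infty\times\CP^1$, since this space has no cohomology in
degree $8$. By Brown \cite{Brown}, the Kervaire invariant therefore extends to a homomorphism
from the bordism group to $\Z/8$. Its value on a manifold is the invariant of a quadratic form
on $H^7$. As $H^7(Z)=0$, the Kervaire invariant of $z_1(F)$ is zero. The result follows from
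Remark \ref{stems}.
\end{proof}

\begin{notation}\label{weights}
Suppose that $T$ acts effectively on $\Sigma$. Write $V=T_p\Sigma$, and let $m$ be the sum of
the squares of its ten weights. Let $n_0$ be the number of odd weights, and let $n_1$ be the
number of weights congruent to $2$ modulo $4$. Thus $1\leq n_0\leq 10$ and
$m\equiv n_0+4n_1\bmod 8$. The fixed set of $C$ has dimension $20-2n_0$, and the fixed set of the
subgroup of order four has codimension $2n_1$ in it.
\end{notation}

\begin{lemma}\label{string}
The integer $m$ is divisible by $8$. Hence either $n_0=4$ and $n_1$ is odd, or $n_0=8$ and
$n_1$ is even.
\end{lemma}

\begin{proof}
The class $[\Sigma]$ extends over $BT^V$. If $n_0$ were odd, then the $22$-cell would be
attached by $\eta$, contradicting $\eta\kb\neq0$. So $n_0$ is even, and the $24$-skeleton has the
form $(S^{20}\vee S^{22})\cup e^{24}$. Let $k\nu$ be the first component of the attaching map.
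The second component is a multiple of $\eta$, so $k\nu[\Sigma]\in\eta\pi_{22}$. This group is
killed by $2$, while $\nu\kb$ has order $8$. Hence $4$ divides $k$.

Twist the $K$-theory Thom class of $V$ by a square root of the determinant. On the
$24$-skeleton, its Chern character is $U(1+my^2/24)$, so it descends to
$S^{20}\cup_{k\nu}e^{24}$. The complex $e$-invariant of $k\nu$ is therefore $\pm m/24$ in
$\Q_2/\Z_2$. Since the complex $e$-invariant vanishes on $4\nu$, we conclude that $8$ divides
$m$.
\end{proof}

\section{Passage to the fixed set of the involution}\label{fixed}

In this section, $T$ acts effectively on $\Sigma$, and we write $F=\Sigma^C$ and $V'=V^C$. By
Lemma \ref{string}, $F$ is a homology sphere of dimension $12$ or $4$. It has an action of
$\bT$, and hence an invariant $z(F):B\bT^{V'}\to\bS$. We show that $z(F)$ may be recovered from
$z(\Sigma)$.

\begin{remark}
We use Lin's theorem \cite{Lin} in the following form. If $A$ is a finite genuine $C$-spectrum,
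then the natural map $\Phi^CA\to A^{tC}$ from the geometric fixed points to the Tate
construction is a completion at $2$. If $A$ is a genuine $T$-spectrum, then this is a map of
spectra with $\bT$-action. Applying $(-)^{tC}$ to the maps of Definition \ref{zdef} for $\Sigma$,
we therefore obtain maps
\[
u_\Sigma^{tC}:F^{V'-TF}\longrightarrow\bS,\qquad z(\Sigma)^{tC}:S^{V'}\longrightarrow\bS
\]
of spectra with $\bT$-action. The second is the composite of the first with the
Pontryagin--Thom collapse for $F$.
\end{remark}

\begin{proposition}\label{phi}
We have $z(\Sigma)^{tC}=z(F)$.
\end{proposition}

\begin{proof}
It suffices to show that $u_\Sigma^{tC}=u_F$. Since $u_F$ is a Thom class, we have
$u_\Sigma^{tC}=\rho\,u_F$ for a class $\rho\in\pi^0((F_{h\bT})_+)$ which restricts to $1$ at $p$.
We must show that $\rho=1$.

Let $Q_k\subset T$ be the subgroup of order $2^k$, and let $\bQ_k=Q_k/C$. By the Atiyah--Segal
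theorem \cite{ASegal}, for a finite $2$-group $Q$ the Borel $KO$-theory of a finite
$Q$-CW pair is the $2$-completion of its genuine equivariant $KO$-theory. The genuine groups
$KO^{-1}_{Q_k}(\Sigma,p)$ and $KO^{-1}_{\bQ_k}(F,p)$ are finite. Indeed, they are finitely
generated, and they vanish rationally because the fixed set of each group element is a homology
sphere of even dimension. Hence the groups
\[
G_k=KO^{-1}(F_{h\bQ_k},B\bQ_k)
\]
are finite. The map $\colim_kB\bQ_k\to B\bT$ is a mod $2$ equivalence, so $\lim_kG_k=0$ by Lemma
\ref{trivial}. It follows that, given $k$, there exists $l\geq k$ such that the restriction
$G_l\to G_k$ is zero.

By Lemma \ref{trivial}, the class $\xi=V-T\Sigma$ vanishes in the $2$-completion of the finitely
generated group $KO^0_{Q_l}(\Sigma,p)$. It therefore has odd order $r$, and $r\xi$ has a genuine
$Q_l$-equivariant stable trivialisation relative to $p$. Such trivialisations form a torsor
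under $KO^{-1}_{Q_l}(\Sigma,p)$, and this finite group surjects onto its $2$-completion. We may
thus choose one which induces the $2$-adic trivialisation $r\theta_\Sigma$ over $BQ_l$.

With this choice, the power $u_\Sigma^{\,r}$ underlies the genuine map $\Sigma^{r\xi}\to\bS$ given
by the trivialisation. Its geometric fixed points are given by the induced trivialisation of
$r(V'-TF)$ over $F$. The Tate construction is lax monoidal, so $(u_\Sigma^{tC})^r$ is, over
$B\bQ_l$, the Thom class of this last trivialisation. The latter differs from $r\theta_F$ by an
element of $G_l$, so the two agree over $B\bQ_k$. Hence $\rho^r=1$ on $F_{h\bQ_k}$.

The class $\rho-1$ is nilpotent on each finite skeleton, and $r$ is odd. Therefore $\rho=1$ on
$F_{h\bQ_k}$. Since $k$ was arbitrary, $\rho=1$.
\end{proof}

\section{A calculation in twisted projective spaces}\label{transfer}

In this section, we fix $n\in\{4,8\}$ and a representation $W$ of $T$ with even weights, such
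that the squares of the weights of $W\oplus n\lambda$ have sum divisible by $8$. Let $X$ be the
Thom spectrum of $-(W\oplus n\lambda)$ over $\CP^\infty$, suspended so that its bottom cell has
dimension zero. We show that no element of $\pi_{19}X$ has order $8$ in $\tmf_{19}X$.

\begin{notation}
Write $X_j$ for the $2j$-skeleton of $X$, and $\varphi_j\in\pi_{2j-1}X_{j-1}$ for the attaching
map of the $2j$-cell. The total Steenrod square is given by
\begin{equation}\label{squares}
\Sq(y^jU)=y^j(1+y)^{j-n}\,U .
\end{equation}
In particular, $\Sq^2(y^jU)=jy^{j+1}U$. We write $\Ext(X_j)$ for the Adams $E_2$-term of $X_j$,
and $e(\varphi_j)\in\Ext^1(X_{j-1})$ for the class of the extension $H^*X_j\to H^*X_{j-1}$. It
represents $\varphi_j$ in filtration one. The class of $\Ext(\F_2)$ called $h$, placed on the
$2j$-cell, is denoted by $h[j]$.
\end{notation}

\begin{remark}\label{split}
The reduced real $K$-theory of $\CP^2$ is infinite cyclic and is detected by $p_1$, and its
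generator $\lambda-2$ has order $24$ in $J(\CP^2)$ \cite{AW}. Hence a representation whose weights
have sum of squares divisible by $8$ has $2$-locally trivial spherical fibration over $\CP^2$.
It follows that
\[
X_2\simeq\CP^2_+\simeq S^0\vee\CP^2 .
\]
If $n=8$, then $X_{10}/X_7$ is a suspension of $(\CP^2)^{-W}$, and so we also have
$X_{10}/X_7\simeq\Sigma^{16}\CP^2_+$.
\end{remark}

\begin{lemma}\label{nodiff}
In stem $19$, the groups $\Ext^0(X_7)$ and $\Ext^1(X_7)$ are zero, and the differential $d_2$
vanishes on $\Ext^2(X_7)$.
\end{lemma}

\begin{proof}
Filter by cells. By Remark \ref{ext}, the only possible contributions in stem $19$ and
filtration at most two are
\[
h_3[6],\quad h_4[2],\qquad h_0h_3[6],\quad h_0h_4[2].
\]
The cells $6$ and $2$ are attached by $\eta$ to the cells $5$ and $1$, and $h_1h_3$ and $h_1h_4$
are nonzero. So the first two do not occur, which proves the first claim. Let
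$I\subset\Ext^{2,21}(X_7)$ be the image of $\Ext^{2,21}(X_2)$. It has codimension at most one, and
any class outside $I$ has leading term $h_0h_3[6]$.

We first show that $d_2$ vanishes on $I$. By Remark \ref{split}, and since
$\Ext^{2,21}(\F_2)=0$, every class in $I$ comes from the summand $\CP^2$ of $X_2$. There, $d_2$
takes values in $\Ext^{4,22}(\CP^2)$. This group is zero, because $\Ext(\F_2)$ has nothing of
filtration four in stem $16$, and $h_1d_0\neq0$.

Suppose that $n=4$. By \eqref{squares}, the submodule $N\subset H^*X_5$ generated by $y^2U$ has
basis $y^2U,\,y^4U$, with $\Sq^4(y^2U)=y^4U$. In $H^*X_6$ we have $\Sq^8(y^2U)=y^6U$ and
$\Sq^4(y^4U)=0$. So the restriction of $e(\varphi_6)$ to $N$ is $h_3$ on the bottom class. The
kernel of $\Ext(\F_2)\to\Ext(N)$ consists of the multiples of $h_2$, and $h_0h_3^2$ is not one
of these, by the vanishing in stem $11$. Hence $h_0h_3\,e(\varphi_6)\neq0$. This means that
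$h_0h_3[6]$ does not lift to $\Ext(X_6)$, so $I$ is the whole group.

Suppose that $n=8$. By Remark \ref{split}, the image of $2\varphi_{10}$ in $\pi_{19}(X_9/X_7)$ is
zero, so $2\varphi_{10}$ lifts to an element $\psi\in\pi_{19}X_7$. By the first claim, $\psi$ has
filtration at least two. It is represented there by a permanent cycle $g\in\Ext^{2,21}(X_7)$,
which maps to $h_0e(\varphi_{10})$ in $\Ext(X_9)$. The submodule $N\subset H^*X_9$ generated by
$y^6U$ has basis $y^6U,\,y^8U$, with $\Sq^4(y^6U)=y^8U$. As before, $e(\varphi_{10})$ restricts to
$h_3$ on the bottom class of $N$. So $g$ restricts to $h_0h_3$, which is nonzero in $\Ext(N)$
because stem $4$ is empty. On the other hand, $N$ maps to zero in $H^*X_2$, so $I$ restricts to
zero. Thus $g\notin I$, and $d_2$ vanishes on the whole group.
\end{proof}

\begin{lemma}\label{etacube}
The composite $\varphi_8\circ\eta^3\in\pi_{18}X_7$ is nonzero.
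\end{lemma}

\begin{proof}
Let $N\subset H^*X_7$ be the submodule generated by $U$. By \eqref{squares}, it has basis $U$ if
$n=8$, and basis $U,\,y^4U$ if $n=4$. In the second case, $\Sq^8U=y^4U$ and $\Sq(y^4U)=y^4U$. In
both cases $\Sq^{16}U=y^8U$ in $H^*X_8$. So $e(\varphi_8)$ restricts to $h_4$ on the bottom class of
$N$. The class $h_1^3h_4$ is nonzero, and it is not a multiple of $h_3$, by the vanishing in stem
$11$. It is therefore nonzero in $\Ext(N)$. Hence $h_1^3e(\varphi_8)$ is a nonzero class of
$\Ext^{4,22}(X_7)$. By Lemma \ref{nodiff}, it is not the target of a differential, so it detects
$\varphi_8\circ\eta^3$.
\end{proof}

\begin{proposition}\label{order}
The image of $\pi_{19}X\to\tmf_{19}X$ is killed by $4$.
\end{proposition}

\begin{proof}
An element of $\pi_{19}X$ comes from $X_9$. The map $\varphi_{10}$ projects to $\eta$ on the top
cell of $X_9$, so after subtracting a multiple of $\varphi_{10}$ we may assume that the element
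comes from $X_8$. Let $k\nu$ be its projection to the top cell of $X_8$. Then
$\varphi_8\circ k\nu=0$. Every nonzero subgroup of $\pi_3$ contains $\eta^3$, so Lemma
\ref{etacube} implies that $k\nu=0$. The element therefore comes from $X_7$.

By Remark \ref{tmf}, the Atiyah--Hirzebruch spectral sequence for $\tmf_{19}X_7$ has
contributions only from $\pi_{17}\tmf$ on cell $1$, from $\pi_{15}\tmf$ on cell $2$, and from
$\pi_9\tmf$ on cell $5$. The last is killed by the differential from cell $6$, which is
multiplication by $\eta$. The other two groups are killed by $2$, so $4\,\tmf_{19}X_7=0$.
\end{proof}

\section{Circle actions on $\Sigma$}\label{circle}

In this section, we return to an effective action of $T$ on $\Sigma$, with $F=\Sigma^C$ and
$V'=V^C$. We show that the invariant $z(F)$ cannot vanish, and we say what this means in each of
the two cases of Lemma \ref{string}.

\begin{notation}
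Let $i:BT^{V'}\to B\bT^{V'}$ be the map induced by $T\to\bT$. For $k\geq0$, let $A_k$ be the
$20$-skeleton of $BT^{V'-k\lambda}$, so that
\[
A_k=(\CP^{k+n_0})^{V'-k\lambda}.
\]
The map $A_{k+1}\to A_k$ induced by the Euler class of $\lambda$ collapses the bottom cell.
\end{notation}

\begin{theorem}\label{nonzero}
The restriction of $z(F)\circ i$ to $A_0$ is nonzero.
\end{theorem}

\begin{proof}
Let $a:BT^{V'}\to BT^V$ be induced by the inclusion $V'\subset V$. The classes $z(\Sigma)\circ a$
and $z(F)\circ i$ are elements of $\pi_0(S^{-V'})^{hT}$. By Proposition \ref{phi}, they have the
same image under
\[
(S^{-V'})^{hT}\longrightarrow(S^{-V'})^{tT}\longrightarrow\bigl((S^{-V'})^{tC}\bigr)^{h\bT}.
\]
For any bounded below spectrum with $T$-action, the second map is a completion at $2$
\cite[Lemma II.4.2]{NS}. Writing $D$ for the functional dual, the description of the Tate
construction in \cite{GM} gives a map
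\[
(S^{-V'})^{tT}\simeq\colim_kD(BT^{V'-k\lambda})\longrightarrow\colim_kDA_k .
\]
The homotopy groups of $DA_k$ stabilise in each degree, so the target is complete. It follows
that the two classes have the same pullback to $A_k$ for all large $k$.

The map $a$ has odd degree on the $20$-cell, since the Euler class of $V/V'$ is an odd multiple
of $y^{n_0}$. The pullback of $z(\Sigma)\circ a$ to $A_k$ is therefore an odd multiple of $\kb$ on
the top cell. Suppose that $z(F)\circ i$ vanishes on $A_0$. Then this pullback is zero, so $\kb$
lies in the image of the connecting map
\[
\pi_1DA_k'\longrightarrow\pi_{20},
\]
where $A_k'=(\CP^{k+n_0-1})^{V'-k\lambda}$ is the $18$-skeleton of $A_k$. By Atiyah duality,
\[
DA_k'\simeq\Sigma^2(\CP^{k+n_0-1})^{-V'-n_0\lambda}=\Sigma^{-18}X_{k+n_0-1},
\]
where $X$ is the spectrum of Section \ref{transfer} for $W=V'$ and $n=n_0$. The hypothesis of
that section holds by Lemma \ref{string}. We may take $k$ so large that this skeleton of $X$ has
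the same $\pi_{19}$ and $\tmf_{19}$ as $X$. The connecting map is induced by a map of spectra, so
Proposition \ref{order} implies that $4\kb=0$ in $\pi_{20}\tmf$. This contradicts Remark
\ref{tmf}.
\end{proof}

\begin{corollary}\label{dichotomy}
If $T$ acts effectively on $\Sigma$, then one of the following holds.
\begin{enumerate}[(1)]
\item We have $n_0=4$, the integer $n_1$ is odd, and $z_1(F)=\kappa$.
\item We have $n_0=8$, the integer $n_1$ is even, and the two weights of $V'$ have different
$2$-adic valuations. Here the valuation of zero is $\infty$.
\end{enumerate}
\end{corollary}

\begin{proof}
If $n_0=8$, the claim follows from Lemma \ref{string}, Lemma \ref{four} and Theorem
\ref{nonzero}. Suppose that $n_0=4$, so that $n_1$ is odd. By Lemma \ref{kervaire} and Theorem
\ref{nonzero}, it suffices to show that if $z_1(F)=0$, then $z(F)\circ i$ vanishes on $A_0$.

As a representation of $\bT$, the space $V'$ has $n_1$ odd weights. So in $B\bT^{V'}$ the
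$18$-cell is attached to the $16$-cell by $\eta$, and the $20$-cell is attached trivially to the
$18$-cell. If $z_1(F)=0$, then $z(F)$ factors through the quotient by the $14$-skeleton. Its
value on the $16$-cell is then killed by $\eta$, and so is zero by Remark \ref{stems}. Hence $z(F)$
factors through the quotient by the $16$-skeleton. The $20$-skeleton of this quotient is
$S^{18}\vee S^{20}$, and we write $(z_3,z_4)\in\pi_{18}\oplus\pi_{20}$ for the restriction to it.

The weights of $V'$ as a representation of $T$ are even. So the quotient of $A_0$ by its
$16$-skeleton is $Y=S^{18}\cup_\eta e^{20}$. The map $Y\to S^{18}\vee S^{20}$ induced by $i$ has
degree $8$ on the $18$-cell and degree $16$ on the $20$-cell. The group $[Y,S^{18}]$ is freely
generated by a map $g$ of degree $2$ on the bottom cell, and $16z_4=0$. Therefore $z(F)\circ i$
is pulled back from the class
\[
(4z_3)\circ g\in[Y,\bS].
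\]
Since $8z_3=0$, this class is given by some $w\in\pi_{20}$ on the top cell. Its image in
$[Y,\tmf]$ is zero, because $\pi_{18}\tmf$ has order two. So the image of $w$ in $\pi_{20}\tmf$
lies in $\eta\,\pi_{19}\tmf=0$. Hence $w=0$ by Remark \ref{tmf}.
\end{proof}

\section{A characteristic class for actions on homology $12$-spheres}\label{class}

In this section, $H$ is a compact Lie group acting on a homology sphere $F$ of dimension $12$.
We do not assume that there is a fixed point. We define a class $q_H\in H^2(BH)$ which extends
the leading term $z_1(F)$, and we derive a relation which holds whenever $q_H\neq0$.

\begin{notation}
Let $B=F_{hH}$, and let $\tau$ be the vector bundle on $B$ induced by $TF$. We identify $H^j(B)$
with $H^j(BH)$ for $j\leq11$.
\end{notation}

\begin{definition}\label{qdef}
The first projection $(F\times F)_{hH}\to B$ is a smooth bundle with fiber $F$, and the diagonal
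is a section. The virtual bundle $\delta=\mathrm{pr}_1^*\tau-\mathrm{pr}_2^*\tau$ is trivialised
along the section. The cohomology of $(F\times F)_{hH}$ relative to the section vanishes below
degree $12$, with coefficients in $\Z_2$ or $\Z/2$. So $\delta$ has a unique lift, relative to the
section, to the fiber of $BO\to(\tau_{\leq4}BO)^\wedge_2$. The Thom spectrum of this fiber completes
to $M\mathrm{String}$. The fiberwise Pontryagin--Thom collapse and the string orientation of
\cite{AHR} now give a map
\[
\zeta:B^\tau\longrightarrow\bigl((F\times F)_{hH}\bigr)^\delta\longrightarrow\tmf .
\]
On the bottom cell, $\zeta$ is the class of $F$ in $\pi_{12}\tmf$. This group is torsion free, and
the Pontryagin numbers of $F$ vanish by the signature theorem, so the class is zero. Since
$\pi_{13}\tmf=0$ and $B^\tau$ is $11$-connected, $\zeta$ lifts uniquely to $\tau_{\geq14}\tmf$.
Define $q_H\in H^2(BH)$ by requiring that the leading term of the lift be
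\[
q_HU\in H^{14}(B^\tau;\pi_{14}\tmf)=H^{14}(B^\tau).
\]
\end{definition}

\begin{remark}\label{compare}
The class $q_H$ is natural under restriction to subgroups. Suppose that $H$ is a circle. By the
uniqueness of the lift of $\delta$, the pullback of $\zeta$ along the section $BH\to B$ given by a
fixed point is the image of $z(F)$ in $\tmf$. Hence $q_H\neq0$ if $z_1(F)=\kappa$.
\end{remark}

Write $\iota\in H^{14}(\tau_{\geq14}\tmf)$ for the fundamental class.

\begin{lemma}\label{operation}
Let $A$ be a spectrum, let $U\in H^{12}(A)$ be the reduction of a class with coefficients in
$\Z_2$, and let $\phi:A\to\tau_{\geq14}\tmf$ be a map such that $\phi^*\iota=\Sq^2U$. Then
\[
\Sq^4\Sq^2U\in\Sq^3H^{15}(A).
\]
\end{lemma}

\begin{proof}
Let $P$ and $P'$ be the Postnikov sections of $\tmf$ with homotopy in degrees $14$ to $16$ and
$15$ to $16$, respectively. Let $\Theta\in H^{18}(P)$ be the next $k$-invariant, composed with the
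homomorphism $\pi_{17}\tmf\to\F_2$ which kills $\eta\,\pi_{16}\tmf$ and is nonzero on $\nu\kappa$.
Then $\phi^*\Theta=0$.

There are no nonzero stable operations of degree two from mod $2$ to integral cohomology, and
the only one of degree three is $\beta\Sq^2$. Hence
$P'\simeq\Sigma^{15}H\F_2\vee\Sigma^{16}H\Z_2$. Since $\eta\kappa\neq0$, the spectrum $P$ is the
fiber of a map
\[
(\Sq^2,\epsilon\beta\Sq^2):\Sigma^{14}H\F_2\longrightarrow\Sigma P',\qquad\epsilon\in\{0,1\}.
\]
Write the restriction of $\Theta$ to $P'$ as
$c_1\Sq^3\iota_{15}+c_2\Sq^2\Sq^1\iota_{15}+c_3\Sq^2\iota_{16}$. We have $c_3=0$ by the choice of
homomorphism. The restriction must vanish when pulled back to $\Sigma^{13}H\F_2$. As
$\Sq^3\Sq^2=0$ and $\Sq^2\Sq^1\Sq^2\neq0$, we have $c_2=0$. It follows that, for any map
$\phi':A\to P$, the class $\phi'^*\Theta$ is determined by $\phi'^*\iota$ modulo $\Sq^3H^{15}(A)$.

Since $\Sq^2\Sq^2$ vanishes on integral classes, the map
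$\Sq^2:\Sigma^{12}H\Z_2\to\Sigma^{14}H\F_2$ lifts to $P$. The pullback of $\Theta$ along a lift has
the form $b_1\Sq^6+b_2\Sq^4\Sq^2$. Therefore, whenever $\phi':A\to P$ satisfies
$\phi'^*\iota=\Sq^2U$, we have
\[
\phi'^*\Theta\equiv b_1\Sq^6U+b_2\Sq^4\Sq^2U\pmod{\Sq^3H^{15}(A)} .
\]

We find $b_1$ and $b_2$ from two examples with even cells. First, take
$A=\Sigma^{14}\CP^2_{-1}$ and $U=y^{-1}$. Then $\Sq^2U=y^0$, $\Sq^6U=y^2$ and $\Sq^4\Sq^2U=0$. Let
$\phi'$ be the composite of $\Sigma^{14}\CP^2_{-1}\to\Sigma^{14}\CP^2_+\to S^{14}$ with $\kappa$.
This lifts to $\tau_{\geq14}\tmf$, so $b_1=0$. Second, take $A=\Sigma^{10}\CP^4$ and $U=y$, so that
$\Sq^4\Sq^2U=y^4$. The quotient $\Sigma^{10}\CP^4/\CP^1$ has the form
$(S^{14}\vee S^{16})\cup e^{18}$, where the first component of the attaching map is an odd multiple
of $\nu$. The map $(\kappa,0)$ extends to a map $\phi'$ into $P$, and the obstruction to lifting it
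further is $\nu\kappa$. So $\phi'^*\Theta=y^4$, and $b_2=1$.
\end{proof}

\begin{proposition}\label{relation}
Suppose that $H^*(BH)$ is a polynomial ring, that $w_1(\tau)=0$, and that $q_H\neq0$. Then
$w_2(\tau)=q_H$, and in $H^{18}(B^\tau)$ we have
\[
\Sq^4\bigl(w_2(\tau)U\bigr)\in\Sq^3\bigl(H^3(BH)\,U\bigr).
\]
\end{proposition}

\begin{proof}
Since $\eta\kappa\neq0$ in $\pi_*\tmf$, we have $\Sq^2\iota=0$. Hence
\[
0=\Sq^2(q_HU)=q_H\bigl(q_H+w_2(\tau)\bigr)U,
\]
and so $q_H=w_2(\tau)$. Thus $q_HU=\Sq^2U$, and Lemma \ref{operation} applies to $\zeta$.
\end{proof}

\section{Actions of larger groups}\label{larger}

In this section, we prove the main result. In each argument, a group contains a circle $T$
acting effectively on $\Sigma$, and $n_0$, $n_1$ and $F=\Sigma^C$ refer to that circle. By
Corollary \ref{dichotomy} and Remark \ref{compare}, we have $q_{\bT}\neq0$ whenever $n_0=4$.

\begin{theorem}\label{su2}
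The group $\SU(2)$ does not act effectively on $\Sigma$.
\end{theorem}

\begin{proof}
Suppose that it does, and let $T$ be a maximal torus. Then $C$ is the center, and $H=\SO(3)$ acts
on $F$. Let $E\subset H$ be a Klein four-group. Its three involutions are conjugate in $H$ to the
involution of $\bT$, so each has fixed set of codimension $2n_1$ in $F$. By \eqref{borelformula},
\[
\dim F^E=\dim F-3n_1\geq-1 .
\]

If $n_0=8$, then $\dim F=4$ and $n_1$ is even, so $n_1=0$. An involution of $H$ then acts trivially
on $F$, and so does the simple group $H$. Both weights of $V'$ are zero, which contradicts
Corollary \ref{dichotomy}.

If $n_0=4$, then $\dim F=12$ and $n_1\in\{1,3\}$. So $F^E$ is nonempty, and at a point of $F^E$ each
nontrivial character of $E$ has multiplicity $n_1$ in the tangent space of $F$. The ring
$H^*(BH)=\F_2[w_2,w_3]$ injects into $H^*(BE)$, so
\[
w(\tau)=(1+w_2+w_3)^{n_1}.
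\]
Thus $w_1(\tau)=0$, $w_2(\tau)=w_2$, $w_3(\tau)=w_3$, and $w_4(\tau)=\binom{n_1}{2}w_2^2$. Using
$\Sq^1w_2=w_3$ and $\Sq^1w_3=0$, we find that
\[
\Sq^4(w_2U)=\Bigl(w_2^3+w_3^2+\tbinom{n_1}{2}w_2^3\Bigr)U\neq0,\qquad
\Sq^3(w_3U)=(w_3^2+w_3^2)U=0 .
\]
The group $H^3(BH)$ is spanned by $w_3$, and $q_H\neq0$ because it restricts to $q_{\bT}$. This
contradicts Proposition \ref{relation}.
\end{proof}

\begin{theorem}\label{so3}
The group $\SO(3)$ does not act effectively on $\Sigma$.
\end{theorem}

\begin{proof}
Suppose that it does, and let $T=\SO(2)$. All involutions of $\SO(3)$ are conjugate. By
\eqref{borelformula}, the fixed set in $\Sigma$ of any Klein four-group has dimension
$20-3n_0\geq-1$. Hence $n_0=4$, and these fixed sets have dimension $8$.

Let $Q\subset T$ be the subgroup of order four, and let $D\subset\SO(3)$ be a dihedral group of order
eight containing $Q$. The Klein four-group $E=D/C$ acts on $F$. Its subgroup $\bQ=Q/C$ has fixed set
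of dimension $12-2n_1$. Its other two subgroups of order two are images of Klein four-groups, so
they have fixed sets of dimension $8$. By \eqref{borelformula}, we have $\dim F^E=8-n_1$. In
particular, $F^E$ is nonempty, since $n_1\leq6$.

Write $H^*(BE)=\F_2[a,b]$, where $c=a+b$ is the character with kernel $\bQ$. At a point of $F^E$, the
characters $a$, $b$ and $c$ have multiplicities $n_1$, $n_1$ and $4-n_1$. Hence
\[
w(\tau)=(1+c+ab)^{n_1}(1+c)^{4-n_1}.
\]
This is congruent to $(1+c)^4$ modulo $ab$. As $n_1$ is odd, we obtain $w_1(\tau)=0$ and
$w_2(\tau)=ab$. Moreover,
\[
\Sq(abU)=ab(1+c+ab)\,w(\tau)\,U\equiv ab(1+c)^5\,U\pmod{(ab)^2U},
\]
so $\Sq^1\Sq^4(abU)=\Sq^5(abU)\neq0$. Since $\Sq^1\Sq^3=0$, the class $\Sq^4(abU)$ is not in the image
of $\Sq^3$.

On the other hand, $q_E$ and $q_{\bT}$ have the same restriction to $\bQ$. The map
$H^2(B\bT)\to H^2(B\bQ)$ is injective, so $q_E\neq0$. This contradicts Proposition \ref{relation}.
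\end{proof}

\begin{theorem}\label{torus}
A torus of rank two does not act effectively on $\Sigma$.
\end{theorem}

\begin{proof}
Suppose that such a torus $R$ acts effectively. Choose a fixed point $p$, and consider the ten
weights of $V=T_p\Sigma$, which are characters of $R$. For an involution $c\in R$, let $n(c)$ be the
number of weights which take the value $-1$ at $c$. Every involution lies in a circle subgroup, so
$n(c)\in\{4,8\}$. If two involutions have $n=8$, then their product has $n\leq4$. We may therefore
choose $c$ with $n(c)=4$. Let $d$ and $cd$ be the other two involutions.

The torus $H=R/\langle c\rangle$ acts on the homology $12$-sphere $\Sigma^c$, and $q_H\neq0$. Let $W$
be the tangent space of $\Sigma^c$ at $p$. Since $H^*(BH)$ is concentrated in even degrees,
Proposition \ref{relation} gives $w_2(W)\neq0$ and $w_2(W)^3+w_2(W)w_4(W)=0$. Hence
\[
w_4(W)=w_2(W)^2 .
\]
For an involution $g\in H$, let $k(g)$ be the number of the six weights of $W$ which take the value
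$-1$ at $g$. The restriction of $w(W)$ to $\langle g\rangle$ is $(1+t^2)^{k(g)}$, where $t$ generates
$H^1$. So $\binom{k(g)}{2}\equiv k(g)\bmod2$, which means that $k(g)$ is congruent to $0$ or $3$
modulo $4$.

The involutions of $H$ are the image $\bar d$ of $d$, and the images $g_1,g_2$ of elements of order
four with square $c$. Each such element lies in a circle subgroup, and $k(g_j)$ is the odd integer
$n_1$ of that circle. Hence $k(g_1)=k(g_2)=3$. We also have
\[
k(\bar d)=\tfrac12\bigl(n(d)+n(cd)-4\bigr)\in\{2,4,6\},
\]
so $k(\bar d)=4$, and we may assume that $n(d)=8$. It follows that exactly two weights of $V$ are
trivial on all involutions of $R$. Write them additively as $2\chi$ and $2\chi'$. They are the
weights of $\Sigma^d$ at $p$. Each of the other four weights of $W$ takes the value $-1$ at exactly
one of $g_1$ and $g_2$, while $2\chi$ takes the value $\chi(c)$ at both, and similarly for $2\chi'$.
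Since $k(g_1)+k(g_2)=6$, we may assume that $\chi(c)=-1$ and $\chi'(c)=1$.

We now find a circle $T$ containing $d$ on which $\chi$ and $\chi'$ have the same $2$-adic valuation.
This will contradict the second case of Corollary \ref{dichotomy}. For any circle containing $d$, the
integer $n_1$ is even, and so $\chi(d)=\chi'(d)$. If this common value is $-1$, then any such circle
will do. Otherwise, $\chi'$ is divisible by $2$ and $\chi$ is not. The kernel of $\chi$ then has an odd
number of components, so $d$ lies in its identity component $T_0$. Write $R=T_0\times T_1$, so that
$d=(-1,1)$ and
\[
\chi=(0,r),\qquad\chi'=(s,s'),
\]
with $r$ odd and $s,s'$ even. If $s=0$, take $T=T_0$. If $s\neq0$ has valuation $v$, take
$T=\{(t,t^{2^v})\}$. This contains $d$ because $v\geq1$. The restrictions of $\chi$ and $\chi'$ are
$2^vr$ and $s+2^vs'$, and both have valuation $v$.
\end{proof}

\begin{corollary}\label{main}
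Let $\Sigma$ be a homotopy $20$-sphere whose order in $\Theta_{20}$ is divisible by $8$. Then $\Sigma$
bounds a spin manifold and has a metric of positive scalar curvature, but its degree of symmetry is at
most one. In particular, every smooth action of $\SU(2)$ on $\Sigma$ is trivial.
\end{corollary}

\begin{proof}
A homotopy sphere bounds a spin manifold unless its dimension is congruent to $1$ or $2$ modulo $8$
\cite{ABP}. A simply connected spin boundary of dimension at least five has positive scalar curvature
\cite{GL}. Finally, a compact Lie group of dimension at least two contains a torus of rank two, or
$\SU(2)$, or $\SO(3)$. These are excluded by Theorems \ref{su2}, \ref{so3} and \ref{torus}.
\end{proof}

\end{document}
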